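\documentclass[12pt,a4paper]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{times}

\newcommand{\dint}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\Id}{I}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}

\allowdisplaybreaks

\title{Asymptotically sharp reverse inequalities for the mean width and the $\ell$-norm of origin symmetric convex bodies
\footnote{{\em AMS 2020 subject classification.}
Primary 52A40; Secondary 52A23, 52A39, 60E15.
\newline
{\em Key words and phrases.} Reverse Urysohn inequality, $\ell$-norm, cube, crosspolytope, Gaussian measure, intrinsic volume, mass transportation, matrix valued entropy.}}
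\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Paouris and Pathak, and independently Bizeul, showed that every convex body has a position in which its mean width is at most a constant multiple of the mean width of the regular crosspolytope of the same volume. The same holds for the $\ell$-norm and the cube. For origin symmetric bodies in $\R^n$, we replace the constant by $1+O((\ln\ln n)^2/\ln n)$. Thus the crosspolytope and the cube are asymptotically extremal in the reverse Urysohn inequality and in its dual. We also show that the crosspolytope is asymptotically extremal for the $k$th intrinsic volume whenever $k=o(n)$, and we prove a dimension free Gaussian version of Ball's volume ratio theorem. The results about the crosspolytope are derived from those about the cube by the symmetric Mahler inequality.
\end{abstract}

\section{Introduction}

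Among convex bodies of given volume in $\R^n$, $n\geq 2$, balls have the smallest surface area and the smallest mean width. Neither quantity is bounded from above, so a reverse inequality makes sense only after the body has been put into its best position by a volume preserving linear map. For the surface area the resulting problem was solved by Ball \cite{Bal91}: in the class of origin symmetric ($o$-symmetric) convex bodies, the worst case is the cube. For the mean width, the natural candidate in this class is the crosspolytope. In this paper we confirm this up to a factor that tends to $1$ with the dimension.

We write $\langle\cdot\,,\cdot\rangle$ and $\|\cdot\|$ for the Euclidean scalar product and norm, $V(\cdot)$ for volume, and $B^n_p$ for the unit ball of the $l_p$ norm. An $o$-symmetric convex body $K$ has the support function $h_K$, the polar $K^\circ$ and the norm $\|\cdot\|_K=h_{K^\circ}$. Throughout, $X$ and $Y$ are independent random vectors in $\R^n$ with the standard Gaussian distribution $\gamma_n$, and $c$ denotes a positive absolute constant whose value may change from line to line. The $\ell$-norm and the mean width of $K$ are given by
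\begin{equation}
\label{mean-ell}
\ell(K)=\E\|X\|_K,\qquad W(K)=\frac{2\,\ell(K^\circ)}{\ell(B^n_2)}.
\end{equation}

If $K$ is normalized by its John or L\"owner ellipsoid, then sharp inequalities for $\ell(K)$ and $W(K)$ are due to Schechtman, Schmuckenschl\"ager \cite{ScS95} and Barthe \cite{Bar98b}, and stability versions to B\"or\"oczky, Fodor, Hug \cite{BFH24}. For example, $\ell(K)\geq\ell(B^n_\infty)$ if $B^n_2$ is the John ellipsoid of $K$. These results do not settle the problem for given volume, where the cube should have the \emph{largest} $\ell$-norm.

For given volume, the work of Figiel, Tomczak-Jaegermann \cite{FiT79} and Pisier (see \cite{Pis89}) yields bounds that exceed the values for the cube and the crosspolytope by a factor of order $\sqrt{\ln n}$. This factor was removed in 2026 by Paouris, Pathak \cite{PaP26} and by Bizeul \cite{Biz26}. Both approaches rely on stochastic localization. The second one builds on Bizeul, Klartag \cite{BiK25} and on the third moment estimates of Chen, Klartag and Letwin (see \cite{Biz26}). In the symmetric case, the outcome is as follows.

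\begin{theo}[Paouris, Pathak; Bizeul; Bizeul, Klartag]
\label{known}
Let $K$ be an $o$-symmetric convex body in $\R^n$.
\begin{enumerate}
\item[{\rm (i)}] If $V(K)=V(B^n_\infty)$, then $\ell(TK)\leq c\,\ell(B^n_\infty)$ for some $T\in SL(n)$.
\item[{\rm (ii)}] If $V(K)=V(B^n_1)$, then $W(TK)\leq c\,W(B^n_1)$ for some $T\in SL(n)$.
\end{enumerate}
\end{theo}

Our main result determines the asymptotic value of the best constant. For $x\geq 1$, let
$$
\varepsilon(x)=\frac{(\ln\ln 16x)^2}{\ln 16x}.
$$

\begin{theo}
\label{main}
Let $K$ be an $o$-symmetric convex body in $\R^n$.
\begin{enumerate}
\item[{\rm (i)}] If $V(K)=V(B^n_\infty)$, then there exists $T\in SL(n)$ such that
$$
\ell(TK)\leq(1+c\,\varepsilon(n))\,\ell(B^n_\infty).
$$
\item[{\rm (ii)}] If $V(K)=V(B^n_1)$, then there exists $T\in SL(n)$ such that
$$
W(TK)\leq(1+c\,\varepsilon(n))\,W(B^n_1).
$$
\end{enumerate}
\end{theo}

The standard positions of $B^n_\infty$ and $B^n_1$ minimize $\ell$ and $W$ over $SL(n)$ (see Giannopoulos, Milman \cite{GiM00}), so the factors in Theorem~\ref{main} cannot be smaller than $1$. Since $\ell(B^n_\infty)\sim\sqrt{2\ln n}$, even the additive error in (i) tends to zero:
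$$
\sup_{K=-K,\ V(K)=2^n}\ \min_{T\in SL(n)}\ell(TK)=\ell(B^n_\infty)+O\left(\frac{(\ln\ln n)^2}{\sqrt{\ln n}}\right).
$$

The same method gives an estimate for the Gaussian measure in which the error does not depend on the dimension.

\begin{theo}
\label{gauss}
Let $t\geq 3$, and let $K\subset\R^n$ be an $o$-symmetric convex body with $V(K)=V(tB^n_\infty)$. Then there exists $T\in SL(n)$ such that
\begin{equation}
\label{gauss-eq}
\gamma_n(TK)\geq\exp\left(-n\,e^{-\frac{t^2}2+c\ln^2t}\right).
\end{equation}
In particular, $\gamma_n(TK)\geq\gamma_n(sB^n_\infty)$ whenever $0<s\leq t-c\,\frac{\ln^2t}{t}$.
\end{theo}

Here $s$ cannot exceed $t$, as the standard position of the cube maximizes the Gaussian measure (see Bobkov \cite{Bob11}). The two ends of the range of $t$ are related to well-known problems.
\begin{itemize}
\item As $t\to\infty$, we recover Ball's volume ratio theorem \cite{Bal89} in each dimension. Indeed, let $V(K)=2^n$, let $T_t$ be given by Theorem~\ref{gauss} for $tK$, and let $r_t$ be the inradius of $T_tK$. Then
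$$
\PP(|X_1|>tr_t)\leq 1-\gamma_n(tT_tK)\leq n\,e^{-\frac{t^2}2+c\ln^2t},
$$
so $\liminf_{t\to\infty}r_t\geq 1$. Hence the John ellipsoid of $K$ has volume at least $V(B^n_2)$. This proof uses neither John's condition nor the Brascamp--Lieb inequality.
\item As $t\to0$, the exact inequality with $s=t$ would imply that the cube has the largest isotropic constant among $o$-symmetric convex bodies. This is an open problem (see \cite{KiM26}).
\end{itemize}

Next we consider the intrinsic volumes $V_k$. Paouris, Pathak \cite{PaP26} proved that the crosspolytope is extremal for $V_k^{1/k}$ up to an absolute constant. We show that the constant tends to $1$ as soon as $k/n\to0$.

\begin{theo}
\label{intrinsic}
Let $1\leq k\leq n-1$. If $K\subset\R^n$ is an $o$-symmetric convex body with $V(K)=V(B^n_1)$, then there exists $T\in SL(n)$ such that
$$
V_k(TK)^{1/k}\leq\left(1+c\,\varepsilon(n/k)\right)V_k(B^n_1)^{1/k}.
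$$
\end{theo}

The map $T$ may depend on $k$. The error term cannot be dropped for all $k$, since for $k=n-1$ the extremal body is the cube \cite{Bal91}. We do not prove that the cube and the crosspolytope are the exact extremizers in Theorem~\ref{main} for a fixed $n$.

To pass from the cube to the crosspolytope, we use the symmetric Mahler inequality
\begin{equation}
\label{mahler}
V(K)V(K^\circ)\geq\frac{4^n}{n!}=V(B^n_1)V(B^n_\infty)
\end{equation}
for $o$-symmetric convex bodies, which is established in the recent preprint \cite{OAI26a}. It enters only in Theorem~\ref{main}~(ii) and Theorem~\ref{intrinsic}. If one uses Kuperberg's bound $\pi^n/n!$ from \cite{Kup08} instead, then these two statements hold with an additional factor $4/\pi$.

All results rest on Theorem~\ref{hessian}, which bounds the volume of a convex body in terms of an even convex function $f$ with $\E D^2f(X)\geq\Id_n$. This condition takes the place of John's decomposition of the identity. We pair $\nabla f$ with the Brenier map from $\gamma_n$ to the uniform distribution on the body, and express their covariance as an integral over a correlation parameter $\rho\in[0,1]$. As $f$ is even, the integral extends to $[-1,1]$; this is the only way in which symmetry enters Theorem~\ref{hessian}. The main step is to view $\rho$ as the sine of the angle of a rotation of the pair $(X,Y)$. On each orbit of this rotation we apply a one-dimensional entropy inequality for matrix valued functions, and this produces the sharp constant.

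Section~\ref{secEntropy} reviews the entropy inequalities that we need, and Section~\ref{secRotation} contains the rotation argument. Theorem~\ref{hessian} is proved in Section~\ref{secTransport}. Theorems~\ref{main}, \ref{gauss} and~\ref{intrinsic} are deduced in Sections~\ref{secEll}, \ref{secGauss} and~\ref{secIntrinsic}.

Several ingredients have earlier sources. Optimal transport was brought to reverse isoperimetric problems by Barthe \cite{Bar98}. The Hessian of the Brenier potential with Gaussian source is the central object in the work on the slicing problem in \cite{OAI26b} and in Kipp, Milman \cite{KiM26}; unlike these papers, we do not differentiate the Monge--Amp\`ere equation. Rotating a Gaussian pair is a device of Maurey and Pisier (see \cite{Pis89}). Positions defined by the Gaussian measure go back to Bobkov \cite{Bob11}, and are the starting point of \cite{PaP26}.

\section{Entropy and Fisher information of matrix valued functions}
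\label{secEntropy}

In this section and the next, all matrices are real, symmetric and of size $n\times n$. We write $A\leq B$ if $B-A$ is positive semidefinite. Let $\tau(A)=\frac1n\tr A$, and for $A\geq0$ let
$$
S(A)=\tau(A\ln A).
$$
If $A$ is positive definite with eigenvalues $a_1,\ldots,a_n$, and $B=[b_{ij}]$ in a corresponding orthonormal eigenbasis, then we set
$$
Q(A,B)=\frac{\dint}{\dint\lambda}\Big|_{\lambda=0}\tau\big(B\ln(A+\lambda B)\big)
=\frac1n\sum_{i,j=1}^nb_{ij}^2\,\frac{\ln a_i-\ln a_j}{a_i-a_j},
$$
where the quotient is $1/a_i$ if $a_i=a_j$. This is a non-negative quadratic form in $B$. The formula shows that $Q(\lambda A,\lambda B)=\lambda Q(A,B)$ and $Q(A+\lambda\Id_n,B)\leq Q(A,B)$ for $\lambda>0$, and that
\begin{equation}
\label{Qshift}
Q(A,B+\lambda A)=Q(A,B)+2\lambda\,\tau(B)+\lambda^2\tau(A),\qquad\lambda\in\R.
\end{equation}
We use two classical convexity theorems.
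\begin{description}
\item[Lieb \cite{Lie73}:] The function $Q(A,B)$ is jointly convex in $(A,B)$.
\item[Lindblad \cite{Lin74}:] The relative entropy $S(A)-\tau(A\ln B)$ is jointly convex in the pair $(A,B)$ of positive definite matrices.
\end{description}
The relative entropy is also homogeneous of degree one. Therefore, if $h$ and $j$ are integrable functions on a bounded open interval with positive definite values, $\bar h=\int h$ and $\bar\jmath=\int j$, then
\begin{equation}
\label{lindblad}
S(\bar h)-\tau(\bar h\ln\bar\jmath)\leq\int\big(S(h)-\tau(h\ln j)\big).
\end{equation}

For $\rho\in[-1,1]$, the Mehler operator is defined by
$$
P_\rho F(x)=\E F\big(\rho x+\sqrt{1-\rho^2}\,Y\big).
$$
It acts entrywise on vectors and matrices, and $P_\rho P_r=P_{\rho r}$. We call a measurable matrix valued function $F$ \emph{regular} if $\delta\Id_n\leq F\leq\delta^{-1}\Id_n$ for some $\delta>0$. In this case $P_\rho F$ is regular and smooth with bounded derivatives for $|\rho|<1$. The Fisher information of a regular $C^1$ function $F$ is
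$$
\cI(F)=\sum_i\E\,Q\big(F(X),\partial_iF(X)\big).
$$
These definitions, and the next lemma, apply to functions of any number of Gaussian variables.

\begin{lemma}
\label{debruijn}
If $F$ is regular, then
$$
\E S(F(X))-S(\E F(X))=\frac12\int_0^1\frac{\cI(P_{\sqrt s}F)}{s}\,\dint s.
$$
\end{lemma}
\begin{proof}
For $\rho\in(0,1)$, the function $F_\rho=P_\rho F$ satisfies $\rho\,\partial_\rho F_\rho=\sum_i(x_i\partial_i-\partial_i^2)F_\rho$. Gaussian integration by parts gives
$$
\rho\,\frac{\dint}{\dint\rho}\E S(F_\rho)=\E\,\tau\big((\ln F_\rho+\Id_n)\,\rho\,\partial_\rho F_\rho\big)
=\sum_i\E\,\tau\big(\partial_i(\ln F_\rho)\,\partial_iF_\rho\big)=\cI(F_\rho),
$$
where all functions are evaluated at $X$. Now $F_0=\E F(X)$, and $F_\rho\to F$ in $L^2$ as $\rho\to1$. It remains to integrate and to substitute $s=\rho^2$.
\end{proof}

The following is a matrix form of the inequality between entropy and Fisher information due to Stam \cite{Sta59}. Inequalities of this kind are known in quantum information theory, see De Palma \cite{DeP18} and Gao, Junge, LaRacuente \cite{GJL18}. We include the usual semigroup proof.

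\begin{lemma}
\label{stam}
Let $L>0$, and let $h$ be a matrix valued $C^1$ function on $\R$ that is positive definite on $(0,L)$ and zero elsewhere. If $\bar h=\int_0^Lh(u)\,\dint u$ and $\sigma>0$, then
$$
\int_0^LS(h)\,\dint u-S(\bar h)\leq\frac{\sigma^2}2\int_0^LQ(h,h')\,\dint u-\Big(1+\frac12\ln(2\pi\sigma^2)\Big)\tau(\bar h).
$$
\end{lemma}
\begin{proof}
Let $F$ be a regular $C^1$ function on $\R$ with bounded derivative. As $(P_\rho F)'=\rho P_\rho(F')$, the joint convexity of $Q$ yields $\cI(P_\rho F)\leq\rho^2\cI(F)$. Hence the right-hand side in Lemma~\ref{debruijn} is at most $\frac12\cI(F)$. After rescaling, this reads
\begin{equation}
\label{lsi}
\int_\R S(F)\,g\,\dint u-S\Big(\int_\R Fg\,\dint u\Big)\leq\frac{\sigma^2}2\int_\R Q(F,F')\,g\,\dint u,
\end{equation}
where $g(u)=(2\pi\sigma^2)^{-1/2}e^{-u^2/(2\sigma^2)}$. We apply \eqref{lsi} to $h/g+\delta\Id_n$ and let $\delta\to0$. Since adding $\delta\Id_n$ does not increase $Q$, inequality \eqref{lsi} holds for $F=h/g$, with the integrals taken over $(0,L)$. On this interval, \eqref{Qshift} gives
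\begin{align*}
S(F)\,g&=S(h)+\Big(\frac{u^2}{2\sigma^2}+\frac12\ln(2\pi\sigma^2)\Big)\tau(h),\\
Q(F,F')\,g&=Q\Big(h,h'+\frac u{\sigma^2}\,h\Big)=Q(h,h')+\frac{2u}{\sigma^2}\,\tau(h')+\frac{u^2}{\sigma^4}\,\tau(h).
\end{align*}
The terms with $u^2$ cancel in \eqref{lsi}, and $\int_0^Lu\,\tau(h')\,\dint u=-\tau(\bar h)$.
\end{proof}

\section{Rotating a Gaussian pair}
\label{secRotation}

In this section, $H$ is a bounded measurable function on $\R^n$ with positive semidefinite values, and $J$ is a measurable function on $\R^n$ with positive definite values such that
\begin{equation}
\label{Jcond}
\E\,\tau(J(X))<\infty\quad\text{and}\quad\E\,\tau(\ln J(X))\geq0.
\end{equation}
The first condition makes the positive part of $\ln J(X)$ integrable, and then the second one does the same for the negative part. Our aim is a lower bound for the integral of
$$
p(\rho)=\E\,\tau\big(P_\rho H(X)\,J(X)\big)\geq0,\qquad\rho\in[-1,1].
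$$

\begin{lemma}
\label{orbit}
If $H$ is regular, $\E H(X)=\Id_n$, $r\in(0,1)$ and $L>0$, then
$$
\int_{-L}^Lp(r\sin w)\,\dint w\geq\sqrt{2\pi e}\,\Big(\cI(P_rH)+\frac{4\pi^2}{L^2}\Big)^{-1/2}.
$$
\end{lemma}
\begin{proof}
For $u\in\R$, let
$$
X^u=X\cos u+Y\sin u,\qquad Y^u=-X\sin u+Y\cos u=\frac{\dint}{\dint u}X^u.
$$
For fixed $u$, the pair $(X^u,Y^u)$ has the same distribution as $(X,Y)$. Let $\chi(u)=\frac2L\sin^2(\pi u/L)$ for $u\in[0,L]$, and $\chi(u)=0$ otherwise. Then
$$
\int_0^L\chi\,\dint u=1,\qquad\int_0^L\frac{(\chi')^2}{\chi}\,\dint u=\frac{4\pi^2}{L^2}.
$$
We set $F=P_rH$, and consider the random matrices
$$
h(u)=\chi(u)F(X^u),\quad j(u)=J(Y^u),\quad\bar h=\int_0^Lh\,\dint u,\quad\bar\jmath=\int_0^Lj\,\dint u.
$$
Note that $\E\bar h=\Id_n$. We estimate $a=\E\,\tau(\bar h\,\bar\jmath)\in(0,\infty)$ from both sides.

As $X^u=Y^v\sin(u-v)+X^v\cos(u-v)$, the conditional expectation of $F(X^u)$ given $Y^v$ is $P_{r\sin(u-v)}H(Y^v)$. Since $p\geq0$, it follows that
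\begin{equation}
\label{aupper}
a=\int_0^L\int_0^L\chi(u)\,p(r\sin(u-v))\,\dint v\,\dint u\leq\int_{-L}^Lp(r\sin w)\,\dint w.
\end{equation}

For the lower bound, we combine \eqref{lindblad} with $\ln\bar\jmath\leq(\ln a-1)\Id_n+\bar\jmath/a$. Almost surely,
$$
(\ln a-1)\,\tau(\bar h)+\frac{\tau(\bar h\,\bar\jmath)}a\geq\tau(\bar h\ln\bar\jmath)
\geq S(\bar h)-\int_0^LS(h)\,\dint u+\int_0^L\tau(h\ln j)\,\dint u.
$$
The expectation of the left-hand side is $\ln a$. The independence of $X^u$ and $Y^u$ implies $\E\,\tau(h(u)\ln j(u))=\chi(u)\,\E\,\tau(\ln J(X))\geq0$. Therefore Lemma~\ref{stam} yields, for every $\sigma>0$,
\begin{equation}
\label{alower}
\ln a\geq1+\frac12\ln(2\pi\sigma^2)-\frac{\sigma^2}2\,b,\qquad\text{where }b=\E\int_0^LQ(h,h')\,\dint u.
\end{equation}

To compute $b$, let $B(u)=\frac{\dint}{\dint u}F(X^u)=\sum_iY^u_i\,\partial_iF(X^u)$. By \eqref{Qshift},
$$
Q(h,h')=\chi\,Q(F(X^u),B)+2\chi'\,\tau(B)+\frac{(\chi')^2}\chi\,\tau(F(X^u)).
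$$
Integrating first with respect to $Y^u$, we find $\E\,Q(F(X^u),B)=\cI(F)$ and $\E\,\tau(B)=0$. Thus $b=\cI(F)+4\pi^2/L^2$. The choice $\sigma^2=1/b$ in \eqref{alower} gives $a\geq\sqrt{2\pi e/b}$, and \eqref{aupper} completes the proof.
\end{proof}

Next we average over $L$ and $r$, which replaces the Fisher information by a uniform bound on $H$.

\begin{prop}
\label{correlation}
Let $\theta\geq2$ and $\Lambda\geq1$. Assume that $0\leq H\leq\Lambda\Id_n$ and $\E H(X)\geq\Id_n$, and that $J$ satisfies \eqref{Jcond}. If
\begin{equation}
\label{psmall}
\int_{-1}^1p(\rho)\,\dint\rho\leq\frac{\sqrt{2\pi e}}\theta,
\end{equation}
then $\ln\Lambda\geq\frac12\theta^2-82\ln^2\theta$.
\end{prop}
\begin{proof}
Let $M=\E H(X)\geq\Id_n$. Replacing $H$ by $M^{-1/2}HM^{-1/2}$ and $J$ by $M^{1/2}JM^{1/2}$ leaves $p$ unchanged and preserves the hypotheses. So we may assume that $\E H(X)=\Id_n$. The claim is trivial for $\theta=2$. If $2<\theta'<\theta$ and $\delta>0$ is small, then $(1-\delta)H+\delta\Id_n$ satisfies the hypotheses with $\theta'$ in place of $\theta$. Hence we may also assume that $H$ is regular.

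Let $i(s)=\cI(P_{\sqrt s}H)/s$ for $s\in(0,1)$. As $S(H)\leq\tau(H)\ln\Lambda$, Lemma~\ref{debruijn} shows that
\begin{equation}
\label{budget}
\int_0^1i(s)\,\dint s=2\,\E S(H(X))\leq2\ln\Lambda.
\end{equation}
For $r=\sqrt s$, Fubini's theorem gives
$$
\int_0^{\pi/2}r\sin L\int_{-L}^Lp(r\sin w)\,\dint w\,\dint L
=\int_{-\pi/2}^{\pi/2}p(r\sin w)\,r\cos w\,\dint w=\int_{-r}^rp(\rho)\,\dint\rho.
$$
We deduce from \eqref{psmall} and Lemma~\ref{orbit} that
$$
\frac1\theta\geq\int_{1/\theta}^{\pi/2}\Big(i(s)+\frac{4\pi^2}{sL^2}\Big)^{-1/2}\sin L\,\dint L.
$$
The measure $\sin L\,\dint L$ on $[1/\theta,\pi/2]$ has mass $m=\cos(1/\theta)\geq1-\frac1{2\theta^2}$, and the integral of $L^{-2}$ with respect to it is at most $\ln(\pi\theta/2)\leq2\ln\theta$. By Jensen's inequality,
$$
\frac1\theta\geq m\Big(i(s)+\frac{8\pi^2\ln\theta}{ms}\Big)^{-1/2}.
$$
As $m\leq1$, it follows that
$$
i(s)+\frac{8\pi^2\ln\theta}s\geq m^3\theta^2\geq\theta^2-\frac32.
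$$
We integrate over $s\in[\theta^{-2},1)$ and use \eqref{budget} to obtain
$$
2\ln\Lambda+16\pi^2\ln^2\theta\geq\Big(\theta^2-\frac32\Big)\big(1-\theta^{-2}\big)\geq\theta^2-\frac52.
$$
Since $8\pi^2<79$ and $\frac54<3\ln^2\theta$, the assertion follows.
\end{proof}

\section{A volume estimate via optimal transport}
\label{secTransport}

\begin{theo}
\label{hessian}
Let $\theta\geq2$, and let $K\subset\R^n$ be a convex body with $V(K)\geq(2\theta)^n$. If an even convex $C^2$ function $f:\R^n\to\R$ satisfies
$$
D^2f\leq\Lambda\Id_n,\qquad\E D^2f(X)\geq\Id_n,\qquad\E\,h_K(\nabla f(X))\leq n,
$$
then $\ln\Lambda\geq\frac12\theta^2-82\ln^2\theta$.
\end{theo}
\begin{proof}
By Brenier's theorem \cite{Bre91}, there is a convex function $\varphi:\R^n\to\R$ such that $\nabla\varphi(X)$ is uniformly distributed on $K$. We write $D^2\varphi$ for its Hessian in the sense of Alexandrov, which is the density of the absolutely continuous part of the distributional Hessian. According to McCann \cite{McC97}, the Monge--Amp\`ere equation
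$$
\det D^2\varphi(x)=V(K)\,(2\pi)^{-n/2}e^{-\|x\|^2/2}
$$
holds almost everywhere. Hence $D^2\varphi$ is positive definite almost everywhere, and
\begin{equation}
\label{logdet}
\E\,\tau\big(\ln D^2\varphi(X)\big)=\frac1n\ln V(K)-\frac12\ln(2\pi e)\geq\ln\frac{2\theta}{\sqrt{2\pi e}}.
\end{equation}

Let $A$ be a smooth function with positive semidefinite values that is bounded together with its first derivatives, and let $\diver A$ be the vector with coordinates $\sum_j\partial_jA_{ij}$. The map $\nabla\varphi$ is bounded, and the singular part of the distributional Hessian of $\varphi$ is positive semidefinite. Therefore integration by parts, first with a cutoff function, yields
\begin{equation}
\label{ibp}
\E\tr\big(A(X)D^2\varphi(X)\big)\leq\E\big\langle A(X)X-\diver A(X),\nabla\varphi(X)\big\rangle.
\end{equation}
Taking $A=\Id_n$, we see that $\E\,\tau(D^2\varphi(X))<\infty$. Together with \eqref{logdet}, this shows that
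$$
J=\frac{\sqrt{2\pi e}}{2\theta}\,D^2\varphi
$$
satisfies \eqref{Jcond}.

Let $H=D^2f$. For $\rho\in(0,1)$, we have
\begin{align*}
\partial_\rho P_\rho(\nabla f)(x)&=\E\Big[H\big(\rho x+\sqrt{1-\rho^2}\,Y\big)\Big(x-\frac{\rho\,Y}{\sqrt{1-\rho^2}}\Big)\Big]\\
&=P_\rho H(x)\,x-\diver P_\rho H(x).
\end{align*}
Thus, by \eqref{ibp}, the derivative of $\rho\mapsto\E\langle P_\rho(\nabla f)(X),\nabla\varphi(X)\rangle$ is at least $\E\tr(P_\rho H(X)D^2\varphi(X))$. This function is continuous on $[0,1]$, and it vanishes at $\rho=0$ because $\nabla f$ is odd. As $\nabla\varphi(X)\in K$, we conclude that
$$
\int_0^1\E\tr\big(P_\rho H(X)D^2\varphi(X)\big)\,\dint\rho\leq\E\langle\nabla f(X),\nabla\varphi(X)\rangle\leq\E\,h_K(\nabla f(X))\leq n.
$$
In the notation of Section~\ref{secRotation}, this says that $\int_0^1p\,\dint\rho\leq\sqrt{2\pi e}/(2\theta)$. Since $H$ is even, we have $P_{-\rho}H=P_\rho H$. Hence \eqref{psmall} holds, and Proposition~\ref{correlation} applies.
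\end{proof}

\section{Proof of Theorem~\ref{main}}
\label{secEll}

We start with the upper bound.

\begin{prop}
\label{ellupper}
Let $K\subset\R^n$ be an $o$-symmetric convex body with $V(K)\geq2^n$. If $\ell(K)\leq\ell(TK)$ for all $T\in SL(n)$, then
$$
\ell(K)^2\leq2\ln16n+c\,(\ln\ln16n)^2.
$$
\end{prop}
\begin{proof}
We write $N=\|\cdot\|_K$ and $\ell=\ell(K)$. If $\tr A=0$, then the derivative of $\lambda\mapsto\E N(e^{\lambda A}X)$ vanishes at $0$. As $\langle\nabla N(x),x\rangle=N(x)$ almost everywhere, we arrive at the usual condition for the minimal position ({\it cf.} \cite{GiM00}),
\begin{equation}
\label{ellposition}
\E\big[\nabla N(X)X^\top\big]=\frac\ell n\,\Id_n.
\end{equation}

Let $\sigma=1/\ln16n$ and $\rho=\sqrt{1-\sigma^2}$. The function $f=\frac n{\ell\rho^2}\,P_\rho N$ is even, convex and smooth, and
$$
\nabla f(x)=\frac n{\ell\rho}\,\E\,\nabla N(\rho x+\sigma Y),\qquad
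D^2f(x)=\frac n{\ell\sigma}\,\E\big[\nabla N(\rho x+\sigma Y)Y^\top\big].
$$
The vector $Z=\rho X+\sigma Y$ is standard Gaussian and $\E(Y\,|\,Z)=\sigma Z$, so \eqref{ellposition} yields $\E D^2f(X)=\Id_n$. For a unit vector $v$, we have $|\langle\nabla N,v\rangle|\leq N(v)$, and Jensen's inequality gives $\ell\geq\E N(\langle Y,v\rangle v)=N(v)\,\E|\langle Y,v\rangle|$. It follows that $D^2f\leq\frac n\sigma\Id_n$. Finally, $h_K(\nabla N)\leq1$ implies $h_{\ell\rho K}(\nabla f)\leq n$.

Let $\theta=\ell\rho$. If $\theta<2$, then there is nothing to prove. Otherwise we apply Theorem~\ref{hessian} to the body $\theta K$, and get
$$
\theta^2\leq2\ln(n\ln16n)+164\ln^2\theta.
$$
This first shows that $\theta^2\leq c\ln16n$, and then that $\theta^2\leq2\ln16n+c\,(\ln\ln16n)^2$. Division by $\rho^2=1-\sigma^2$ only changes the constant $c$.
\end{proof}

For the lower bounds, let $Z_1\geq\ldots\geq Z_n$ be the absolute values of the coordinates of $X$ in decreasing order, and let $G(x)=\PP(|X_1|>x)$ for $x\geq0$. We recall the standard estimates
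\begin{equation}
\label{tail}
\frac{e^{-x^2/2}}{c\,(1+x)}\leq G(x)\leq e^{-x^2/2}.
\end{equation}

\begin{lemma}
\label{order}
If $1\leq j\leq n$, then $(\E Z_j)^2\geq2\ln(16n/j)-c\ln\ln(16n/j)$.
\end{lemma}
\begin{proof}
The random variable $G(Z_j)$ is the $j$th smallest of $n$ independent uniform variables in $[0,1]$. As $G$ is convex, $G(\E Z_j)\leq\E\,G(Z_j)=j/(n+1)$. Hence $\E Z_j\geq q$, where $G(q)=j/n$. By \eqref{tail}, we have $q^2\leq2\ln(n/j)$ and $q^2\geq2\ln(n/j)-2\ln(c\,(1+q))$, which yields the claim.
\end{proof}

We compare the upper and the lower bounds by the following observation. If $x\geq1$, and $a,b>0$ satisfy
\begin{equation}
\label{compare}
a^2\leq2\ln16x+c\,(\ln\ln16x)^2,\qquad b^2\geq\max\Big\{\frac2\pi,\;2\ln16x-c\ln\ln16x\Big\},
\end{equation}
then $a\leq(1+c\,\varepsilon(x))\,b$. Indeed, $a^2-b^2\leq c\,(\ln\ln16x)^2$ and $b^2\geq c^{-1}\ln16x$.

\begin{proof}[Proof of Theorem~\ref{main}]
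The function $T\mapsto\ell(TK)=\E\|T^{-1}X\|_K$ attains its minimum on $SL(n)$, because $A\mapsto\E\|AX\|_K$ is a norm on the space of matrices. We have $\ell(B^n_\infty)=\E Z_1\geq\sqrt{2/\pi}$. By Proposition~\ref{ellupper} and Lemma~\ref{order}, the numbers $a=\min_T\ell(TK)$ and $b=\ell(B^n_\infty)$ satisfy \eqref{compare} with $x=n$ whenever $V(K)\geq2^n$. This proves (i).

If $V(K)=V(B^n_1)$, then $V(K^\circ)\geq2^n$ by \eqref{mahler}. We apply the previous paragraph to $K^\circ$, and obtain (ii) from \eqref{mean-ell} and $(TK)^\circ=T^{-\top}K^\circ$.
\end{proof}

\section{Proof of Theorem~\ref{gauss}}
\label{secGauss}

We fix $t\geq3$, and set $\sigma=1/t$ and $\omega(\theta)=\exp(-\frac12\theta^2+82\ln^2\theta)$. For an $o$-symmetric convex body $K$, let
$$
\psi_K(x)=-\ln\PP(x+\sigma Y\in K),\qquad\Psi(K)=\E\,\psi_K(X).
$$
The function $\psi_K$ is non-negative, even and smooth, and it is convex by Pr\'ekopa's theorem. Jensen's inequality gives
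\begin{equation}
\label{Psijensen}
\Psi(K)\geq-\ln\gamma_n\big((1+\sigma^2)^{-1/2}K\big).
\end{equation}
Let $\xi_x$ have the distribution of $x+\sigma Y$ conditioned to lie in $K$. Differentiating under the integral sign, we find
\begin{equation}
\label{psider}
\E\,\xi_x=x-\sigma^2\nabla\psi_K(x),\qquad
D^2\psi_K(x)=\sigma^{-2}\Id_n-\sigma^{-4}\Cov(\xi_x)\leq t^2\Id_n.
\end{equation}
In particular, $\Psi(K)$ is finite. The next lemma bounds the rate at which $\Psi$ decreases under dilations.

\begin{lemma}
\label{rate}
Let $V(K)=(2s)^n$, where $\theta=s/(1+\sigma^2)\geq2$. If $\Psi(K)\leq\Psi(TK)$ for all $T\in SL(n)$, then
$$
-\frac{\dint}{\dint\lambda}\Big|_{\lambda=0}\Psi(e^\lambda K)\leq2nt^2\,\omega(\theta).
$$
\end{lemma}
\begin{proof}
We write $\psi=\psi_K$. For any $n\times n$ matrix $A$,
$$
\PP(x+\sigma Y\in e^{\lambda A}K)=\frac{e^{\lambda\tr A}}{(2\pi\sigma^2)^{n/2}}\int_K\exp\Big(-\frac{\|e^{\lambda A}z-x\|^2}{2\sigma^2}\Big)\,\dint z.
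$$
Hence the derivative of $\psi_{e^{\lambda A}K}(x)$ at $\lambda=0$ is $-\tr(AM(x))$, where, by \eqref{psider},
\begin{align*}
M(x)&=\Id_n-\sigma^{-2}\,\E\big[\xi_x(\xi_x-x)^\top\big]\\
&=\sigma^2D^2\psi(x)+\big(x-\sigma^2\nabla\psi(x)\big)\nabla\psi(x)^\top.
\end{align*}
As $\xi_x\in K$, the matrix $M(x)$ grows at most linearly in $x$, uniformly over bounded families of bodies. So $T\mapsto\Psi(TK)$ is a $C^1$ function on $GL(n)$, and we may differentiate under the expectation. The minimality of $\Psi(K)$ implies that $\E M(X)=\alpha\Id_n$ for some $\alpha\in\R$, and the quantity to be estimated is $n\alpha$. Gaussian integration by parts gives
\begin{equation}
\label{alphaiso}
\alpha\Id_n=(1+\sigma^2)\,\E D^2\psi(X)-\sigma^2\,\E\big[\nabla\psi(X)\nabla\psi(X)^\top\big]\leq(1+\sigma^2)\,\E D^2\psi(X).
\end{equation}

If $y\in K$ and $\lambda>0$, then $K+\lambda y\subset(1+\lambda)K$, and hence $\psi_{(1+\lambda)K}(x+\lambda y)\leq\psi(x)$. Differentiation at $\lambda=0$ shows that $\langle\nabla\psi(x),y\rangle\leq\tr M(x)$. Therefore
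\begin{equation}
\label{flux}
\E\,h_K(\nabla\psi(X))\leq n\alpha,
\end{equation}
and $\alpha>0$ because $\psi$ is not constant.

According to \eqref{psider}, \eqref{alphaiso} and \eqref{flux}, Theorem~\ref{hessian} applies to the function $f=(1+\sigma^2)\psi/\alpha$ and the body $(1+\sigma^2)^{-1}K$, with $\Lambda=2t^2/\alpha$. It yields $\alpha\leq2t^2\omega(\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gauss}]
The body $K_0=t^{-1}K$ has volume $2^n$. For $\lambda\in\R$, let
$$
F(\lambda)=\inf_{T\in SL(n)}\Psi(e^\lambda TK_0).
$$
If $T\in SL(n)$ tends to infinity, then the minimal width of $TK_0$ tends to zero. By \eqref{Psijensen}, the infimum is therefore attained, and the minimizers stay in a compact set when $\lambda$ is bounded. Since $\Psi(e^\lambda TK_0)$ is $C^1$ in $(\lambda,T)$, the function $F$ is locally Lipschitz.

If $F$ is differentiable at $\lambda$, and $T$ is a minimizer for $\lambda$, then $F'(\lambda)=\partial_\lambda\Psi(e^\lambda TK_0)$. Hence Lemma~\ref{rate} gives
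$$
-F'(\lambda)\leq2nt^2\,\omega\Big(\frac{e^\lambda}{1+\sigma^2}\Big)
$$
for almost all $\lambda$ with $e^\lambda\geq2(1+\sigma^2)$. Moreover, $0\leq F(\lambda)\leq\Psi(e^\lambda K_0)\to0$ as $\lambda\to\infty$, by dominated convergence.

Let $e^{\lambda_0}=t\sqrt{1+\sigma^2}$ and $\theta_0=t/\sqrt{1+\sigma^2}$, so that $4\leq t^2-1\leq\theta_0^2\leq t^2$. For a minimizer $T$ at $\lambda_0$, we deduce from \eqref{Psijensen} that
$$
-\ln\gamma_n(TK)\leq F(\lambda_0)\leq2nt^2\int_{\theta_0}^\infty\omega(\theta)\,\frac{\dint\theta}\theta
\leq c\,nt^2\,\omega(\theta_0)\leq n\,e^{-\frac{t^2}2+c\ln^2t}.
$$
For the third inequality we used that $(\ln\omega)'(\theta)\leq-1$ for all $\theta$ larger than an absolute constant. This proves \eqref{gauss-eq}.

Finally, let $0<s\leq t-c_1\ln^2t/t$. Then $s^2\leq t^2-c_1\ln^2t$, and \eqref{tail} shows that
$$
-\ln\gamma_n(sB^n_\infty)\geq n\,G(s)\geq\frac{n}{c\,(1+t)}\,e^{-\frac{t^2}2+\frac{c_1}2\ln^2t}.
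$$
If $c_1$ is a sufficiently large absolute constant, then \eqref{gauss-eq} yields $\gamma_n(TK)\geq\gamma_n(sB^n_\infty)$.
\end{proof}

\section{Proof of Theorem~\ref{intrinsic}}
\label{secIntrinsic}

It is convenient to normalize the intrinsic volumes by
$$
v_k(K)=\frac{(k!\,V_k(K))^{1/k}}{\sqrt{2\pi}}.
$$
We have $V_1(K)=\sqrt{2\pi}\,\E\,h_K(X)$, and the Alexandrov--Fenchel inequality implies $k!\,V_k\leq V_1^k$ (see McMullen \cite{McM91}). Thus
\begin{equation}
\label{vkv1}
v_k(K)\leq v_1(K)=\ell(K^\circ).
\end{equation}
This suffices for small $k$. For large $k$, we bound $v_k(K)$ by the Gaussian measure of the polar.

\begin{lemma}
\label{wills}
If $K$ is an $o$-symmetric convex body and $t>0$, then
$$
v_k(K)\leq t\,\Big(\frac{e\sqrt k}{\gamma_n(tK^\circ)}\Big)^{1/k}.
$$
\end{lemma}
\begin{proof}
For $\lambda>0$, let $\phi(x)=\frac12\,{\rm dist}(x,\lambda K)^2$. By Hadwiger's formula \cite{Had75} for the Wills functional,
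$$
(2\pi)^{-n/2}\int_{\R^n}e^{-\phi}\,\dint x=\sum_{j=0}^n\Big(\frac\lambda{\sqrt{2\pi}}\Big)^jV_j(K)\geq\frac{(\lambda v_k(K))^k}{k!}.
$$
The Legendre transform of $\phi$ is $\phi^*(y)=\lambda h_K(y)+\frac12\|y\|^2$, and hence
$$
(2\pi)^{-n/2}\int_{\R^n}e^{-\phi^*}\,\dint y=\E\,e^{-\lambda h_K(X)}\geq e^{-\lambda t}\,\gamma_n(tK^\circ).
$$
Ball's functional Santal\'o inequality \cite{Bal86} states that $\int e^{-\phi}\int e^{-\phi^*}\leq(2\pi)^n$ for every even convex function $\phi$ with $0<\int e^{-\phi}<\infty$. So the product of the two right-hand sides is at most $1$. We take $\lambda=k/t$, and use $k!\leq e\sqrt k\,(k/e)^k$.
\end{proof}

\begin{lemma}
\label{cross}
If $1\leq k\leq n-1$, then $v_k(B^n_1)\geq\max\{\sqrt{2/\pi},\,\E Z_{k+1}\}$.
\end{lemma}
\begin{proof}
The crosspolytope has $2^{k+1}\binom n{k+1}$ faces of dimension $k$. Each of them has volume $\sqrt{k+1}/k!$ and external angle
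$$
\sqrt{\frac{k+1}{2\pi}}\int_0^\infty e^{-(k+1)x^2/2}\,(1-G(x))^{n-k-1}\,\dint x,
$$
see Betke, Henk \cite{BeH93}. Let $g(x)=-G'(x)=\sqrt{2/\pi}\,e^{-x^2/2}$. As $Z_{k+1}$ has the density $(k+1)\binom n{k+1}\,g\,G^k(1-G)^{n-k-1}$, we obtain
$$
v_k(B^n_1)^k=(k+1)\binom n{k+1}\int_0^\infty g^{k+1}(1-G)^{n-k-1}\,\dint x=\E\Big[\Big(\frac{g(Z_{k+1})}{G(Z_{k+1})}\Big)^k\Big].
$$
The claim now follows from $g(x)/G(x)\geq\max\{\sqrt{2/\pi},x\}$ and Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intrinsic}]
Let $x=n/k$. By Lemma~\ref{cross}, Lemma~\ref{order} and $k+1\leq2k$, the number $b=v_k(B^n_1)$ satisfies the second inequality in \eqref{compare}. It remains to find $T\in SL(n)$ such that
\begin{equation}
\label{vkgoal}
v_k(TK)^2\leq2\ln16x+c\,(\ln\ln16x)^2.
\end{equation}
We have $V(K^\circ)\geq2^n$ by \eqref{mahler}, and we distinguish two cases.

Case 1: $k<(\ln16n)^2$. Then $\ln16n\leq\ln16x+2\ln\ln16n$. As $2\ln y\leq\frac34y$ for $y>0$, we also have $\ln16n\leq4\ln16x$. Therefore \eqref{vkgoal} follows from \eqref{vkv1} and Proposition~\ref{ellupper}, applied to the position of $K^\circ$ with minimal $\ell$-norm.

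Case 2: $k\geq(\ln16n)^2$. We define $t>0$ by
$$
t^2=2\ln16x+c_1(\ln\ln16x)^2,
$$
where $c_1\geq9$. Then $t\geq3$ and $\ln t\leq\ln(2+c_1)\cdot\ln\ln16x$. Hence we can fix the absolute constant $c_1$ so large that, with the constant $c$ from \eqref{gauss-eq},
$$
n\,e^{-\frac{t^2}2+c\ln^2t}\leq\frac k{\ln16x}.
$$
The body $tK^\circ$ contains a dilate of itself of volume $(2t)^n$. So Theorem~\ref{gauss} provides $T\in SL(n)$ with $\gamma_n(t(TK)^\circ)\geq\exp(-k/\ln16x)$. In addition, $\frac1k\ln(e\sqrt k)\leq1/\sqrt k\leq1/\ln16x$. Lemma~\ref{wills} now yields
$$
v_k(TK)\leq t\,e^{2/\ln16x},
$$
which implies \eqref{vkgoal}.
\end{proof}

\end{document}
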